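\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathsf E}\renewcommand{\P}{\mathsf P}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathcal C}\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}\newcommand{\K}{\mathcal K}
\newcommand{\TT}{\mathcal T}\newcommand{\RR}{\mathcal R}
\newcommand{\eps}{\varepsilon}\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title{Strong well-posedness of the stochastic heat equation\\ with drift of regularity above $-9/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
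\maketitle

\begin{abstract}
We study the stochastic heat equation on the circle driven by space-time white noise,
$$\partial_t u=\tfrac12\partial_x^2u+b(u)+\dot W,$$
where $b$ belongs to the Besov space $\mathcal B^\alpha_{\infty,\infty}$. Strong well-posedness is known for $\alpha>-1$ and weak well-posedness for $\alpha>-3/2$. We prove strong well-posedness for all $\alpha>-9/4$: after one explicit counterterm is subtracted, the solutions of the mollified equations converge in probability, and the limit does not depend on the mollification. No counterterm is needed if $b$ is the second derivative of an $L^p$ function with $p>4$, which includes the pinning drift $\delta_0'$. The number $-9/4$ is the exponent $3/4$ of Mytnik and Perkins, shifted by three derivatives. The proof uses no perturbative expansion. It combines the Gibbs structure of the equation with the comparison principle, couplings and stochastic sewing.
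\end{abstract}

\tableofcontents

\section{Introduction}

White noise gives a meaning to reaction-diffusion equations whose reaction term is only a distribution. A basic question is how rough this term can be while the solution is still determined by the noise. We study it for
\begin{equation}\label{SHE}\tag{SHE}
\partial_tu_t(x)=\tfrac12\partial_x^2u_t(x)+b(u_t(x))+\dot W_t(x),\qquad t>0,\ x\in\T:=\R/\mathbb Z,
\end{equation}
with $b\in\C^\alpha:=\mathcal B^\alpha_{\infty,\infty}(\R)$. Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} proved strong well-posedness for $\alpha>-1$ and weak existence for $\alpha>-3/2$. Butkovsky and Mytnik \cite{BM} proved weak uniqueness in the latter range. These works leave open whether the weak solutions are strong, and whether anything survives below $-3/2$.

We show that \eqref{SHE} has a canonical \emph{strong} solution for every $\alpha>-9/4$ (Theorem~\ref{t:main} and Corollary~\ref{c:besov}). For $\alpha\le-2$ our construction renormalises the drift. The convenient parameter is then a function $h$, three derivatives smoother than $b$, with
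\begin{equation}\label{miura}
b=\M(h):=-\tfrac14\bigl(h''+(h')^2\bigr)'.
\end{equation}
The main theorem says that the solution map extends continuously from smooth $h$ to all $h$ that are H\"older continuous of order $\gamma>3/4$.

\begin{table}[h]\centering
\begin{tabular}{lll}\toprule
Reference&Drift&Result\\\midrule
\cite{GP}&bounded&strong well-posedness\\
\cite{ABLM}&$\C^\alpha$, $\alpha>-1$; finite measures&strong well-posedness\\
\cite{ABLM,BM}&$\C^\alpha$, $\alpha>-3/2$&weak well-posedness\\
Corollary~\ref{c:sob}&$W^{-2,p}$, $p>4$; $\C^\alpha$, $\alpha>-2$&strong convergence, no counterterm\\
Corollary~\ref{c:besov}&$\C^\alpha$, $\alpha>-9/4$&strong convergence, one counterterm\\\bottomrule
\end{tabular}
\caption{Results for \eqref{SHE}.}
\end{table}

\subsection{Background, proof strategy and related literature}

The exponent $-3/2$ marks the end of the first-order theory. Let $V$ solve the linear equation. In the parabolic H\"older scale, $b'(V)$ has regularity $(\alpha-1)/2$ and $u-V$ has regularity $2+\alpha/2$. Their product appears in any expansion of $b(u)$ around $b(V)$, and the two exponents have a positive sum only if $\alpha>-3/2$. Power counting suggests that an expansion valid down to $-9/4$ would need cancellations at second and third order.

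We avoid the expansion by using the invariant measure. Bounebache and Zambotti \cite{BZ} used it to construct weak solutions when $b$ is a measure. For the drift \eqref{miura} it is the law of a bridge of the diffusion $dX=h'(X)\,dx+dB$, in which $x$ plays the role of time. (The map $v\mapsto v'+v^2$ is the Miura map; see \cite{KPST} for its action on distributions.) On short intervals this law can be transported to the Brownian bridge by a map close to the identity, and all the cancellations we need follow from this fact.

The exponent $3/4$ is familiar from the equation with multiplicative noise $\sigma(u)\dot W$. There, pathwise uniqueness holds if $\sigma$ is H\"older of order greater than $3/4$ \cite{MP} or equal to $3/4$ \cite{LXY}, and it can fail below $3/4$ \cite{MMP}. We find that the drift $\M(h)$ acts on the difference of two solutions like a multiplicative noise whose coefficient has the regularity of $h$. Our last step sums local errors of size $o(T)$ over time steps of length $T$, using an $L^1$ bound. This is the mechanism of Li, Xiong and Yang \cite{LXY}. In their setting the $L^1$ bound comes from a linear equation; here obtaining it is a main part of the work.

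Several other ideas are borrowed. Bounding additive functionals of a reversible process through its Dirichlet form is classical \cite{KL,Wu}; see \cite{GJ} for its use with singular SPDEs. Steering one solution towards another and paying by Girsanov's theorem is the strategy of \cite{KS,BM}. The dyadic martingale decomposition in Section~\ref{s:short} is that of L\^e's stochastic sewing lemma \cite{Le}. Ruling out blow-up with an invariant measure and the strong Feller property follows Hairer and Mattingly \cite{HM}.

Section~\ref{s:main} states the results and outlines the proof. Section~\ref{s:aux} contains bounds for smooth drifts, and Section~\ref{s:proofs} passes to the limit. Three technical lemmas are proved in the appendix.

\medskip\noindent\textbf{Convention on constants.} We fix $\gamma\in(3/4,1)$ and $N\ge1$. The letter $K$ denotes absolute constants, which appear in exponents and may change from line to line. The parameter $\eta>0$ is small in terms of $\gamma$ and of these finitely many constants. Unless stated otherwise, the constants $C$ and $r_0$ depend only on $\gamma,\eta,N$. A quantity is $O(r^\infty)$ if it is at most $C_kr^k$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(r^\infty)$.

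\section{Main results}\label{s:main}

\subsection{Strong well-posedness}

A function on $\R$ is called \emph{smooth} if all its derivatives of order at least one are bounded. Put
$$[h]_\gamma:=\sup_{0<|z-z'|\le1}\frac{|h(z)-h(z')|}{|z-z'|^\gamma}.$$
Throughout this section, $W$ is a fixed space-time white noise, and the initial condition $u_0$ is deterministic and H\"older continuous of every order less than $1/2$.

\begin{theorem}\label{t:main}
Let $\gamma\in(3/4,1)$. Let $h_n,c_n$ be smooth functions with $\sup_n([h_n]_\gamma+\|c_n\|_\infty)<\infty$. Suppose that $h_n\to h$ locally uniformly and $c_n\to c$ as distributions. Let $u^n$ solve \eqref{SHE} with drift $\M(h_n)+c_n$, initial condition $u_0$ and noise $W$.

Then, for every $T$, the sequence $u^n$ converges in probability in $C([0,T]\times\T)$. The limit is adapted to the completed filtration of $W$. It depends on $(h,c)$, but not on the approximating sequences.
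\end{theorem}

To treat a given $b\in\C^\alpha$, fix an even $\varrho\in C_c^\infty(\R)$ equal to $1$ near the origin, and define the Fourier multipliers
$$\mathsf Lb:=\varrho(i\partial)b,\qquad \mathsf Hb:=-4\partial^{-3}(b-\mathsf Lb).$$
As in \cite{ABLM,BM}, we say that $b_n\to b$ in $\C^{\alpha-}$ if the sequence is bounded in $\C^\alpha$ and converges in $\C^{\alpha'}$ for all $\alpha'<\alpha$.

\begin{corollary}\label{c:besov}
Let $\alpha>-9/4$, and let smooth functions $b_n$ converge to $b$ in $\C^{\alpha-}$. Then the solutions of \eqref{SHE} with drifts
$$b_n-\tfrac12(\mathsf Hb_n)'(\mathsf Hb_n)''$$
converge in probability, uniformly on compact sets. The limit does not depend on the sequence $(b_n)$.
\end{corollary}

For the next statement put $\|Q\|_{p,\mathrm{ul}}:=\sup_z\|Q\|_{L^p([z,z+1])}$.

\begin{corollary}\label{c:sob}
Let $p>4$. Let $Q_n,c_n$ be smooth with $\sup_n(\|Q_n\|_{p,\mathrm{ul}}+\|c_n\|_\infty)<\infty$. Suppose that $Q_n\to Q$ in $L^p_{\mathrm{loc}}$ and $c_n\to c$ as distributions. Then the solutions of \eqref{SHE} with drifts $Q_n''+c_n$ converge in probability, uniformly on compact sets. The limit depends only on $b=Q''+c$.
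\end{corollary}

Corollary~\ref{c:sob} applies to all $b\in\C^\alpha$ with $\alpha>-2$. In particular, the weak solutions of \cite{BM} are limits in law of a sequence that converges in probability. It also applies to derivatives of finite measures. For example, $b=a\delta_0'$, $a\in\R$, gives the Langevin dynamics of a string that is rewarded or penalised by its local time at zero. Finally, the sharp embedding $W^{-2,p}\subset\C^{-2-1/p}$ shows that it covers drifts of regularity arbitrarily close to $-9/4$.

\begin{remark}
As is usual for singular SPDEs, the solution is defined as the common limit of the smooth approximations. We treat only periodic boundary conditions and H\"older initial data. We do not prove that $-9/4$ is optimal, although the counterexample of \cite{MMP} suggests it.
\end{remark}

\subsection{Overview of the proofs}

This subsection is informal and ignores arbitrarily small losses in the exponents. Let $D$ be the difference between the solution and the solution of the linear equation with the same data.

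\emph{The drift is small at small scales.} Over a time $r^2$ the noise moves the solution by $r^{1/2}$. We show that $D$ is of order $r^{(1+\gamma)/2}$, uniformly in the mollification. For stationary solutions this follows from an integration by parts formula for the bridge. For deterministic data we trap the solution between controlled stationary solutions.

\emph{The mean drift is Lipschitz.} The size bound and the comparison principle imply that influence travels only a distance $r$ in time $r^2$. These two facts give a gradient estimate for the Markov semigroup. Consequently $A_t(u_0):=\E D_t$ is a Lipschitz function of $u_0$, with constant $t^{\gamma/4}$. The gradient estimate also lets us pass to the limit in the Dirichlet forms, so $A_t$ converges as the mollification is removed.

\emph{Sewing.} Start two approximations from the same state, and let $\mathsf d$ be their distance on $[0,T]$. Decompose the difference into martingale increments at dyadic time scales $\tau$. Each increment has size $\tau^{\gamma/4}\min(\mathsf d,\tau^{1/4})$, and increments in different parabolic boxes are almost uncorrelated. Hence
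$$\mathsf d\lesssim\sum_\tau(T/\tau)^{1/4}\tau^{\gamma/4}\min(\mathsf d,\tau^{1/4})\lesssim T^{1/4}\mathsf d^\gamma,\qquad\text{so that}\qquad\mathsf d\lesssim T^{\frac1{4(1-\gamma)}}.$$
This is $o(T)$ exactly when $\gamma>3/4$. By comparison and the gradient estimate, local errors are not amplified in the mean. Their sum over $1/T$ steps therefore tends to zero.

\section{Preliminaries and auxiliary bounds}\label{s:aux}

In this section $b=\M(h)$, where $h$ is smooth and $[h]_\gamma\le N$. All bounds are uniform over such $h$.

We write $\|\cdot\|$, $\|\cdot\|_1$, $\|\cdot\|_2$ for the supremum, $L^1$ and $L^2$ norms in space, and $\|\cdot\|_{L_m}$ for the norm of $L^m(\Omega)$. The heat semigroup on $\T$ is $P_t$, with kernel $p_t$. The stochastic convolution is $V$, and the Markov semigroup of \eqref{SHE} is $\TT_t$. Put
$$U_t:=P_tu_0+V_t,\qquad D_{s,t}:=\int_s^tP_{t-\sigma}b(u_\sigma)\,d\sigma,\qquad D_t:=D_{0,t},\qquad A_t(u_0):=\E D_t,$$
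so that $u=U+D$. For $u\in C(\T)$ let $[u]$ be its H\"older seminorm of order $\frac12-\eta$. We call $u$ \emph{$r$-regular} if $[u]\le3r^{-\eta}$.

\subsection{Standard facts}

For (F2) and the description of the reversible measures in (F3), see, e.g., \cite{DZ}.

\medskip\noindent\textbf{(F1)} The solution is a pathwise function of the initial condition and the noise. Suppose that two solutions with the same drift are ordered on the parabolic boundary of a rectangle, and that inside it their noises differ by a function of the corresponding sign. Then they are ordered in the rectangle. Indeed, their difference solves a heat equation with bounded potential and a signed source.

\medskip\noindent\textbf{(F2)} Let $C^1_b$ consist of the bounded $F\colon C(\T)\to\R$ whose derivative has a density $\nabla_yF(u)$ that is bounded and continuous in $(u,y)$. For such $F$, the function $\nabla_y\TT_tF(u)$ is continuous in $(t,u,y)$ and bounded, with a bound depending on $b$ and $F$. For large $t$ the bound follows from the Bismut--Elworthy--Li formula.

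\medskip\noindent\textbf{(F3)} By an \emph{$h$-bridge} we mean a bridge of $dX=h'(X)\,dx+dB$. By the formulas of Girsanov and It\^o, its density with respect to the Brownian bridge is proportional to $\exp(-\frac12\int(h''+(h')^2)(u(x))\,dx)$. It is therefore the reversible measure $\nu$ of \eqref{SHE} on an interval with Dirichlet boundary conditions. The Dirichlet form is $\frac12\int\|\nabla g\|_2^2\,d\nu$, and smooth cylindrical functions form a core.

If $h$ is periodic, the same holds on $\T$ for $u$ taken modulo the period. The measure $\nu$ is then the mixture of the $h$-bridges from $a$ to $a$ on $[0,1]$, weighted by the transition density from $a$ to $a$.

\medskip\noindent\textbf{(F4)} In the variable $\int e^{2h}$, the generator of $X$ is the divergence form operator with coefficient $\frac12e^{4h}$. Hence its transition density has two-sided Gaussian bounds depending only on $\osc h$ \cite{Ar}. It converges locally uniformly when $h$ converges uniformly \cite{St}. Consequently, an $h$-bridge over an interval of length $l$ whose endpoints differ by at most $R\sqrt l$ satisfies
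\begin{equation}\label{tail}
\P\bigl(|u(x)-u(x')|>\lambda|x-x'|^{1/2}\bigr)\le Ce^{CR^2-\lambda^2/C},\qquad C=C(\osc h).
\end{equation}

\noindent\textbf{(F5)} For deterministic $\phi\in L^2(dt\,dx)$ there are white noises $\dot W$ and $\dot W+\theta\phi$, with $\theta$ a real random variable, such that $\P(\theta\ne1)\le\|\phi\|_{L^2}$. To see this, use a maximal coupling of the Gaussian components along $\phi$.

\medskip\noindent\textbf{(F6)} Let $u$ be the stationary process in (F3). Let $\mathcal U\in L^1(\nu)$ be bounded above, and suppose that $\int\mathcal Ug^2\,d\nu\le\frac12\int\|\nabla g\|_2^2\,d\nu$ for all smooth cylindrical $g$. Then $\E\exp\int_0^1\mathcal U(u_s)\,ds\le1$. This is the Feynman--Kac bound \cite{KL,Wu}.

\medskip
Finally, \eqref{SHE} is invariant under the scaling $u\mapsto l^{-1/2}u(l^2\cdot,l\,\cdot)$, $h\mapsto h(l^{1/2}\cdot)$.

\subsection{Bounds for stationary solutions}

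We call $(\eps,\Lambda)$ \emph{admissible} if $\eps\le\eps_0$ and $(\log\eps)^2\le\Lambda\le\eps^{-\eta_0}$. Here $\eps_0,\eta_0$ are small absolute constants, so that every expression $\eps\Lambda^K$ below is small. In this subsection we assume
\begin{equation}\label{small}
|h(z)|\le\eps,\qquad|h(z)-h(z')|\le\eps|z-z'|^\gamma\qquad\text{for all }z,z'.
\end{equation}

\begin{lemma}\label{l:stein}
Let $(\eps,\Lambda)$ be admissible and assume \eqref{small}. Let $\nu$ be the $h$-bridge from $0$ to $0$ on an interval containing $[-1,1]$, and let $\varphi(x)=(1-|x|)_+$. There are functions $Y(u)\in L^2$ and $\RR(u)\in\R$ such that
\begin{equation}\label{stein}
\int\langle\varphi,b(u)\rangle\,g\,d\nu=\int\bigl(\langle Y,\nabla g\rangle+\RR g\bigr)\,d\nu
\end{equation}
for all smooth cylindrical $g$. They satisfy $\|Y\|_2\le C$ and $\int\RR^2d\nu\le C\Lambda$. Moreover, $\|Y\|_2+|\RR|\le\eps\Lambda^K$ on a set $G$ with $\nu(G^c)\le Ce^{-\Lambda/C}$.
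\end{lemma}

\begin{proof}
Put $\mathsf m(u):=2u(0)-u(-1)-u(1)$. By (F3) and the Cameron--Martin formula,
\begin{equation}\label{ibp}
2\int\langle\varphi,b(u)\rangle g\,d\nu=\int\bigl(\mathsf m\,g-\langle\varphi,\nabla g\rangle\bigr)d\nu .
\end{equation}
We derive a second integration by parts formula that almost cancels the right-hand side.

Let $\mathsf s'=e^{-2h}$. Then $y=\mathsf s(u)$ is a bridge of $dy=\sigma(y)\,dB$, where $\sigma=\mathsf s'\circ\mathsf s^{-1}$. The function $\sigma^2-1$ satisfies \eqref{small} with $C\eps$ in place of $\eps$.

We build $y$ on $[-1,1]$ by successive midpoints. Let $Q$ be one of the $2^k$ dyadic subintervals of length $2^{1-k}$. Given the values at the endpoints of $Q$, write the value at its midpoint as the $\Phi(\xi_Q)$-quantile of its conditional law, where $\Phi$ is the normal distribution function. The $\xi_Q$ are functions of $u$. They are independent standard normal variables, independent of $u$ outside $(-1,1)$. Write $\xi_0$ for the variable of $Q=[-1,1]$.

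Let $G_1$ be the event that $|y(1)-y(-1)|^2\le\Lambda$ and that $\xi_Q^2\le\Lambda+4k$ for all $Q$ of every depth $k\ge1$. It does not involve $\xi_0$. By \eqref{tail} and a union bound, $\nu(G_1^c)\le Ce^{-\Lambda/C}$.

Work on $G_1\cap\{\xi_0^2\le\Lambda\}$. We apply Lemma~\ref{l:mid} to each $Q$, rescaled to length $2$. If the rescaled increment of $y$ over $Q$ is at most $R$, then the rescaled increments over its halves are at most $R/\sqrt2+\sqrt2(|\xi_Q|+1)$. By induction, the rescaled increments at depth $k$ are at most $10\sqrt{\Lambda+4k}$. So the lemma applies at every depth.

Let $J_k$ be the piecewise linear interpolation of $\partial_{\xi_0}y$ at the points constructed up to depth $k$. By the chain rule and Lemma~\ref{l:mid},
$$\|J_0-\varphi/\sqrt2\|\le\eps\Lambda^K,\qquad\|J_k-J_{k-1}\|\le2\eps\Lambda^K2^{-k/4}\|J_{k-1}\|.$$
Hence $\xi_0\mapsto y\in C([-1,1])$ is continuously differentiable. Since $\mathsf s'=1+O(\eps)$, we get
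\begin{equation}\label{close}
\|\sqrt2\,\partial_{\xi_0}u-\varphi\|+|\mathsf m-\sqrt2\,\xi_0|\le\eps\Lambda^K.
\end{equation}

Let $\chi=\chi_0(\xi_0)\mathbf 1_{G_1}$. Here $\chi_0$ is $1$-Lipschitz with values in $[0,1]$, equals $1$ for $\xi_0^2\le\Lambda/2$, and vanishes for $\xi_0^2\ge\Lambda$. Gaussian integration by parts in $\xi_0$ gives
$$\int(\xi_0\chi-\partial_{\xi_0}\chi)g\,d\nu=\int\chi\langle\partial_{\xi_0}u,\nabla g\rangle\,d\nu.$$
Together with \eqref{ibp}, this yields \eqref{stein} with
$$2Y=\sqrt2\,\chi\,\partial_{\xi_0}u-\varphi,\qquad2\RR=\mathsf m-\sqrt2(\xi_0\chi-\partial_{\xi_0}\chi).$$
The bounds follow from \eqref{close} and \eqref{tail}, with $G=G_1\cap\{\xi_0^2<\Lambda/2\}$.
\end{proof}

\begin{proposition}\label{p:stat}
Let $(\eps,\Lambda)$ be admissible, and suppose that $h(l^{1/2}\cdot)$ satisfies \eqref{small}. Let $\bar u$ be the stationary solution on an interval of length $l$ with the same Dirichlet value at both ends. Let $S_t$ be the Dirichlet heat semigroup and $\bar D_t=\int_0^tS_{t-s}b(\bar u_s)\,ds$. Then
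$$\P\Bigl(\sup_{t\le l^2}\|\bar D_t\|>\eps\Lambda^Kl^{1/2}\Bigr)\le e^{-\Lambda/C}.$$
\end{proposition}

\begin{proof}
By scaling and translation, take the interval to be $[0,1]$ and the boundary value to be $0$. A \emph{test function of level $j\ge1$} is the product of the indicator of a dyadic time interval of length $4^{-j}$ in $[0,1]$ and a hat function $\varphi(2^j(\cdot-x))$, where $x\in2^{-j}\mathbb Z\cap(0,1)$. There are at most $8^j$ of them. By Lemma~\ref{l:schauder} it suffices to show that, outside an event of probability $e^{-\Lambda/C}$,
\begin{equation}\label{boxes}
\Bigl|\iint\psi\,b(\bar u)\Bigr|\le\eps\Lambda^K2^{j/4}\,2^{-3j/2}\quad\text{for all $j$ and all $\psi$ of level $j$}.
\end{equation}
Rescale the support of $\psi$ to $[0,1]\times[-1,1]$. This preserves \eqref{small}. The integral becomes $2^{-3j/2}\mathcal I$, where $\mathcal I=\int_0^1\langle\varphi,b(\bar u_s)\rangle ds$ in the new variables.

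Let $\theta>0$ and let $(Y,\RR)$ satisfy \eqref{stein}. Apply \eqref{stein} to $g^2$ and use $2\theta^{-1}|g\langle Y,\nabla g\rangle|\le\frac12\|\nabla g\|_2^2+2\theta^{-2}\|Y\|_2^2g^2$. This shows that (F6) applies to
$$\mathcal U=\pm\theta^{-1}\langle\varphi,b(u)\rangle-2\theta^{-2}\|Y\|_2^2-\theta^{-1}|\RR|.$$
So, with probability at least $1-2e^{-\lambda}$,
\begin{equation}\label{FK}
|\mathcal I|\le\theta\lambda+\int_0^1\bigl(2\theta^{-1}\|Y\|_2^2+|\RR|\bigr)(\bar u_s)\,ds.
\end{equation}

If $2^{-j}\ge\eps^8$, use Lemma~\ref{l:stein} with $\theta=\eps\Lambda^K$ and $\lambda=\Lambda$. The times at which $\bar u_s\in G$ contribute at most $3\theta$ to the integral in \eqref{FK}. By stationarity, the other times contribute a variable with mean at most $C\theta^{-1}\Lambda e^{-\Lambda/C}$. Since $\Lambda\ge(\log\eps)^2$, Markov's inequality and a union bound give \eqref{boxes} for these $j$.

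If $2^{-j}<\eps^8$, use \eqref{ibp}, that is, $Y=-\varphi/2$ and $\RR=\mathsf m/2$. Take $\theta=1$. By \eqref{tail} and Jensen's inequality, $\int_0^1|\mathsf m(\bar u_s)|ds$ has Gaussian tails. Thus $|\mathcal I|\le C(\Lambda+j)$ outside an event of probability $e^{-\Lambda-3j}$. Since $\eps2^{j/4}\ge2^{j/8}$, this gives \eqref{boxes} for the remaining $j$.
\end{proof}

\subsection{Bounds for deterministic initial conditions}

From now on $\ell:=r^{1-\eta}$.

\begin{proposition}\label{p:apriori}
There is an absolute constant $K_1$ with the following property. Put $\delta(r):=r^{(1+\gamma)/2-K_1\eta}$. If $r\le r_0$ and $[u_0]\le r^{-2\eta}$, then
$$\P\Bigl(\sup_{t\le r^2}\|D_t\|>\delta(r)\Bigr)\le\exp(-r^{-\eta}).$$
\end{proposition}

We take $\eta$ so small that the exponent in $\delta(r)$ is at least $4/5$.

\begin{proof}
Let $E(r)=\{\sup_{t\le r^2}\|D_t\|\le\delta(r)\}$. Since $b$ is bounded, $E(r')$ is the sure event for small $r'$. The hypothesis persists when $r$ decreases. It therefore suffices to prove
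\begin{equation}\label{onestep}
\P(E(r/2)\setminus E(r))\le\exp(-r^{-2\eta})
\end{equation}
and to sum over dyadic scales.

Put $\Theta=r^{1/2-4\eta}$ and $\delta_*=\delta(r)/12$. Cover $\T$ by the middle halves of $O(1/\ell)$ intervals $I$ of length $2\ell$. Let $z_I$ be the value of $u_0$ at the centre of $I$. By Gaussian estimates for $V$, outside an event of probability $\exp(-r^{-3\eta})$,
\begin{equation}\label{range}
|U_t(y)-z_I|\le\Theta/2\qquad\text{for all $I$, $y\in I$, $t\le r^2$}.
\end{equation}

\textbf{Step 1: a controlled stationary solution.} Fix $I$. Let $h^I=(h-h(z_I))\chi((\cdot-z_I)/\Theta)$, where $\chi$ is smooth, equals $1$ on $[-2,2]$ and is supported in $[-3,3]$. Then $\M(h^I)=b$ on $[z_I-\Theta,z_I+\Theta]$. Proposition~\ref{p:stat} applies to $h^I$ with $l=2\ell$, $\eps=C\Theta^\gamma$ and $\Lambda=r^{-10\eta}$. We choose $K_1$ so that $\eps\Lambda^Kl^{1/2}\le\delta_*$.

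Put $\bar a=z_I+2\Theta$. Let $\bar u_0$ be independent of $W$, with the law of the $h^I$-bridge from $\bar a$ to $\bar a$ on $I$ conditioned on $\|\bar u_0-\bar a\|\le\Theta$. The conditioning event has probability at least $1/2$ by \eqref{tail} and chaining. Define
$$g=u_0+\delta(r/2)+\delta_*-\bar u_0,\qquad\phi_t=4r^{-2}S_tg\,\mathbf 1_{t\le r^2/4}.$$
Let $\bar u$ solve the equation on $I$ with drift $\M(h^I)$, boundary value $\bar a$, initial condition $\bar u_0$ and noise $\dot W+\phi$. On \eqref{range} we have $\|g\|\le C\Theta$; since $u_0=U_0$ is deterministic, this bound always holds. Hence $\|\phi\|^2_{L^2}\le Cr^{-2}\Theta^2\ell=Cr^{-9\eta}$.

After a Girsanov change of measure, the law of $\bar u$ has density at most $2$ with respect to the stationary law. The Cauchy--Schwarz inequality and Proposition~\ref{p:stat} give
\begin{equation}\label{bar}
\P\Bigl(\sup_{t\le r^2}\|\bar D_t\|>\delta_*\Bigr)\le2\exp\bigl(Cr^{-9\eta}-r^{-10\eta}/C\bigr).
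\end{equation}

The control is chosen so that $\bar u_t=\bar U_t+\bar D_t$ for $t\ge r^2/4$. Here $\bar U$ solves the linear equation on $I$ with noise $\dot W$, boundary value $\bar a$ and initial condition $u_0+\delta(r/2)+\delta_*$. The function $\bar U-U-\delta(r/2)-\delta_*$ solves the heat equation with zero initial condition. On \eqref{range} its boundary values lie in $[0,3\Theta]$. So it is nonnegative, and on the middle half of $I$ it is at most $C\Theta e^{-\ell^2/(8r^2)}\le\delta_*$.

\textbf{Step 2: comparison.} Work on the intersection of $E(r/2)$, \eqref{range} and the complements of the events in \eqref{bar}. Let $\zeta$ be the first time at which $\|D_t\|=\delta(r)$; then $\zeta>r^2/4$. Up to time $\zeta\wedge r^2$ we have $|u-z_I|\le\Theta$ on $I$. So $u$ solves the equation with drift $\M(h^I)$ there, and $u\le\bar a$ on $\partial I$. At time $r^2/4$,
$$\bar u\ge\bar U-\delta_*\ge U+\delta(r/2)\ge u,$$
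and afterwards the two noises agree. By (F1), $u\le\bar u$ on $[r^2/4,\zeta\wedge r^2]\times I$. Hence, on the middle half of $I$,
$$D\le\delta(r/2)+3\delta_*<\delta(r).$$
The symmetric construction gives the lower bound, outside a further event as in \eqref{bar}. The middle halves cover $\T$, so $\zeta>r^2$. This proves \eqref{onestep}.
\end{proof}

\begin{corollary}\label{c:bounds}
Let $m\ge1$ and $r\le r_0$.
\begin{enumerate}
\item[(i)] For all $u_0\in C(\T)$, $a\in\R$ and $T$, we have $\bigl\|\sup_{t\le T}\|u_t-a\|\bigr\|_{L_m}\le\|u_0-a\|+C_{m,T}$.
\item[(ii)] If $u_0$ is $r$-regular, then $\bigl\|\sup_{t\le r^2}\|D_t\|\bigr\|_{L_m}\le C_m\delta(r)$.
\item[(iii)] If $u_0$ is $r$-regular, then $\sup_{t\le r^2}[u_t]\le[u_0]+1$ w.o.p.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Cut $[0,T]$ into steps of length $r^2$. At the start of each step, compare $u$ with the solutions started from the constants $\max u$ and $\min u$. By Proposition~\ref{p:apriori}, w.o.p. no step increases $\|u-a\|$ by more than $1$. So $\sup_{t\le T}\|u_t-a\|\le\|u_0-a\|+\lceil T/r^2\rceil$ w.o.p. Since $r$ is arbitrary, all moments are bounded.

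(ii) Combine Proposition~\ref{p:apriori} with (i).

(iii) We have $[P_tu_0]\le[u_0]$, and $\sup_{t\le r^2}[V_t]\le1/2$ w.o.p. Let $r_j=2^{-j}r$. By the Markov property and Proposition~\ref{p:apriori}, the following holds w.o.p. for all $j\ge0$ and all multiples $s\le r^2$ of $r_j^2$: if $[u_s]\le4r^{-\eta}$, then $\|D_{s,t}\|\le Cr_j^{4/5}$ for $t\in[s,s+2r_j^2]$.

The function $t\mapsto[D_t]$ is continuous. Fix $t\le r^2$ such that $[D_s]\le1/2$ for all $s\le t$. Let $s_j$ be the largest multiple of $r_j^2$ in $[0,t-r_j^2]$, or $0$ if there is none. Then $D_t=\sum_jP_{t-s_{j+1}}D_{s_j,s_{j+1}}$. Since $[P_\tau f]\le C\tau^{-1/4}\|f\|$, we get $[D_t]\le C\sum_jr_j^{4/5-1/2}<1/2$. So $[D_t]$ never reaches $1/2$.
\end{proof}

We will use (i) without comment to discard events of probability $O(r^\infty)$ inside expectations.

\subsection{Locality}

\begin{lemma}\label{l:local}
Let $u,\wt u$ be solutions with $r$-regular initial conditions, driven by white noises $W,\wt W$ on the same probability space. Suppose that the initial conditions agree, and the noises agree, within distance $2\ell$ of $x$. Then, uniformly in $s\le t\le r^2$,
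$$\|D_{s,t}(x)-\wt D_{s,t}(x)\|_{L_2}=O(r^\infty).$$
\end{lemma}

No joint adaptedness of the two noises is assumed.

\begin{proof}
We have $D_{s,t}=(u_t-V_t)-P_{t-s}(u_s-V_s)$, and the heat kernel has Gaussian tails. By this and interpolation between $L_1$ and $L_4$, it suffices to show that $\E|u_t(x)-\wt u_t(x)|=O(r^\infty)$ whenever the data agree within distance $\ell$ of $x$.

\textbf{Step 1: reduction to ordered data.} Let $\chi\ge0$ be a cutoff with $|\chi'|\le C/\ell$. Take it to be supported in $\{\ell/2\le|y-x|\le\ell\}$ and equal to $1$ on $\{5\ell/8\le|y-x|\le7\ell/8\}$. Let $u^\pm$ be the solutions with noise $W$ and initial conditions $u_0\pm r^{1/2}\chi$.

At the two points $x\pm3\ell/4$, the following hold w.o.p. for all $t\le r^2$. First, $|U-\wt U|\le r$. Second, $P_t\chi\ge1/2$. Third, all four drift terms are at most $\delta(r)$. Hence $u^-\le u,\wt u\le u^+$ at these two points, and by (F1) also between them. It remains to show that
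\begin{equation}\label{means}
\E u^+_t(x)-\E u_t^-(x)\le O(r^\infty).
\end{equation}
This involves only marginal laws, so we may now couple the noises of $u^+$ and $u^-$ as we wish.

\textbf{Step 2: blocking the influence.} Fix $k\in\mathbb N$. For $i=1,\dots,k$ let $d_i=\ell/4-i\ell/(8k)$ and
$$\phi_i(t,y)=t^{-5/8}\,\mathbf 1\bigl(\bigl||y-x|-d_i\bigr|\le\sqrt t\bigr),\qquad t\le r^2.$$
For small $r$ these functions have disjoint supports, and $\|\phi_i\|_{L^2}=4r^{1/4}$. Apply (F5) successively to $i=1,2,\dots$, stopping at the first success. We obtain white noises with $\dot W^+=\dot W^--\sum_i\theta_i\phi_i$. Outside an event of probability $(4r^{1/4})^k$, there is an index $i$ with $\theta_i=1$ and $\theta_j=0$ for $j>i$. Moreover $\max_j|\theta_j|\le r^{-1}$ w.o.p.

Consider $u^+_t-u^-_t$ at the points $x\pm d_i$. The force $\phi_i$ contributes at most $-t^{3/8}/C$. The initial conditions and the forces $\phi_j$, $j<i$, contribute at most $Cr^{-1}\exp(-\ell^2/(C_kt))\le t$. By Proposition~\ref{p:apriori} at all dyadic scales, w.o.p. the drift terms contribute at most $Ct^{2/5}$ for all $t\le r^2$. Since $3/8<2/5$, we get $u^+\le u^-$ at both points for all $t\le r^2$.

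Between these points the initial conditions agree and $\dot W^+-\dot W^-=-\phi_i\le0$. So $u^+_t(x)\le u_t^-(x)$ by (F1). As $k$ is arbitrary, \eqref{means} follows.
\end{proof}

\subsection{Gradient bounds}

Put $\K_H:=\{u\in C(\T):[u]\le H\}$, equipped with the supremum distance.

\begin{proposition}\label{p:grad}
Let $\rho\le r_0$, $t\ge\rho^2$ and $[u],[u']\le\rho^{-\eta}$. For bounded measurable $F$,
\begin{equation}\label{feller}
|\TT_tF(u)-\TT_tF(u')|\le C\rho^{-3/2-\eta}\|F\|_\infty\|u-u'\|_1.
\end{equation}
Moreover, for each $H$ and $t_*>0$, the functions $\nabla_y\TT_tF$ are equicontinuous on $\K_H$. This holds uniformly in $y$, in $t\ge t_*$, in $h$, and in $F\in C^1_b$ with $\|F\|_\infty\le1$.
\end{proposition}

\begin{proof}
Inequality \eqref{feller} is a total variation bound, so it suffices to take $F\in C_b^1$ with $\|F\|_\infty\le1$. Put $f_t=\TT_tF$ and $\kappa=3/2+\eta$. Let $\mathsf S$ be the supremum of $\rho^\kappa|\nabla_yf_t(u)|$ over all $y$ and all $(\rho,t,u)$ as in the statement. It is finite by (F2). Since the sets $\K_H$ are convex, we have to show that $\mathsf S\le C$.

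Fix $\rho,t,u,y$. For $t'\ge t/2$, the function $f_{t'}$ is Lipschitz on $\K_{2\rho^{-\eta}}$ for the norm $\|\cdot\|_1$, with constant $L:=1+C\rho^{-\kappa}\mathsf S$. Indeed, use the definition of $\mathsf S$ with $2^{-1/\eta}\rho$ in place of $\rho$.

Let $s_k=2^{-k}$, $r_k=s_k^{1/\kappa}$ and $t_k=r_k^2$. We consider only $k$ with $r_k\le\rho/2$. Let $\chi_k$ be a smooth cutoff supported within distance $r_k^{1-\eta}$ of $y$ and equal to $1$ within half that distance. Put $\psi_k=\chi_k\,p_{t_k}(\cdot-y)$, so that $\|\psi_k\|_1\le1$ and $[s_k\psi_k]\le1$. For the solution started from $u$, define
$$a_k(s)=\E f_{t-t_k}(u_{t_k}+s\psi_k),\qquad g_k=\frac{a_k(s_k)-a_k(0)}{s_k}.$$
Then $a_k(0)=f_t(u)$, and $g_k\to\nabla_yf_t(u)$ by (F2). We claim that
\begin{equation}\label{cauchy}
|g_k-g_{k+1}|\le CLr_k^\eta.
\end{equation}

By Corollary~\ref{c:bounds}(iii), all configurations below lie in $\K_{2\rho^{-\eta}}$ outside an event of probability $O(r_k^\infty)$. On that event we use $|f|\le1$. We also use the following bound. Suppose two solutions have $r_k$-regular initial conditions, and their initial conditions and white noises agree outside the support of $\chi_k$. Then for $\tau\le t_k$,
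\begin{equation}\label{L1}
\E\|D_\tau-\wt D_\tau\|_1\le Cr_k^{1-\eta}\delta(r_k)+O(r_k^\infty)\le s_kr_k^\eta.
\end{equation}
This follows from Corollary~\ref{c:bounds}(ii) within distance $3r_k^{1-\eta}$ of $y$, and from Lemma~\ref{l:local} elsewhere.

Put $s=s_{k+1}$. First, restart the equation at time $t_{k+1}$ from $u_{t_{k+1}}+s\psi_{k+1}$, with the same noise, and call the solution $\wt u$. Then $a_{k+1}(s)=\E f_{t-t_k}(\wt u_{t_k})$. We have $\|P_{t_k-t_{k+1}}\psi_{k+1}-\psi_k\|_1=O(r_k^\infty)$. So \eqref{L1} gives $\E\|\wt u_{t_k}-u_{t_k}-s\psi_k\|_1\le Csr_k^\eta$, and
\begin{equation}\label{first}
|a_{k+1}(s)-a_k(s)|\le CLsr_k^\eta.
\end{equation}

Second, let $\phi_\tau=st_k^{-1}\chi_k\,p_\tau(\cdot-y)$ for $\tau\le t_k$. Then $\|\phi\|_{L^2}\le Csr_k^{-3/2}\le Cr_k^\eta$, and $\int_0^{t_k}P_{t_k-\tau}\phi_\tau\,d\tau$ equals $s\psi_k$ up to $O(r_k^\infty)$ in $L^1$. Now let $\wt u$ start from $u$ at time $0$, driven by the white noise $\dot W+\theta\phi$ of (F5). On $\{\theta=1\}$ we have $\wt u_{t_k}-u_{t_k}-s\psi_k=\wt D_{t_k}-D_{t_k}+O(r_k^\infty)$.

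Put $\Xi=f_{t-t_k}(\cdot+s\psi_k)-f_{t-t_k}$. On the configurations in question, $|\Xi|\le Ls$ and $\Xi$ is $2L$-Lipschitz. Since $\wt u$ has the same law as $u$, \eqref{L1} yields
\begin{equation}\label{second}
|a_k(2s)-2a_k(s)+a_k(0)|=|\E\,\Xi(u_{t_k}+s\psi_k)-\E\,\Xi(\wt u_{t_k})|\le CLsr_k^\eta.
\end{equation}
Since $s_k=2s$, the bounds \eqref{first} and \eqref{second} imply \eqref{cauchy}.

Summing \eqref{cauchy}, we obtain
\begin{equation}\label{approx}
|\nabla_yf_t(u)-g_k|\le CLr_k^\eta.
\end{equation}
Take the smallest permitted $k$ and use $|g_k|\le2/s_k\le C\rho^{-\kappa}$. We get $\mathsf S\le C+Cr_0^\eta\mathsf S$. Thus $\mathsf S\le C$ if $r_0$ is small, and \eqref{feller} follows.

Finally, as a function of $u$, $g_k$ is $\TT_{t_k}$ applied to a function bounded by $2/s_k$. By \eqref{feller} it is Lipschitz on $\K_H$, with a constant depending only on $k$ and $H$. Together with \eqref{approx}, this gives the equicontinuity.
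\end{proof}

\begin{lemma}\label{l:lip}
Let $H\ge1$ and $r\le r_0(H)$. For random elements $u,u'$ of $\K_H$,
$$\sup_x\|A_{r^2}(u)(x)-A_{r^2}(u')(x)\|_{L_2}\le r^{\gamma/2-K\eta}\sup_x\|u(x)-u'(x)\|_{L_2}+O(r^\infty).$$
\end{lemma}

\begin{proof}
Let $\beta_\tau(u)$ be the mean of $D_{\tau,2\tau}$ for the solution started from $u$. With $\tau_k=2^{-k}r^2$ we have $A_{r^2}=\sum_{k\ge1}P_{r^2-2\tau_k}\beta_{\tau_k}$. By Minkowski's inequality it suffices to prove the following, for deterministic $u,u'\in\K_H$ and $\tau=\rho^2\le r^2$:
\begin{equation}\label{beta}
|\beta_\tau(u)(z)-\beta_\tau(u')(z)|\le\rho^{\gamma/2-1-K\eta}\int_{I}|u-u'|\,dy+O(\rho^\infty).
\end{equation}
Here $I$ is the interval of radius $5\rho^{1-\eta}$ around $z$.

By Corollary~\ref{c:bounds}, $|\beta_\tau|\le C\delta(\rho)$. This proves \eqref{beta} if $|u-u'|\ge\rho^{1/2}$ throughout $I$. Otherwise $|u-u'|\le CH|I|^{1/2-\eta}$ on $I$. Let $\chi$ be a cutoff supported in $I$, equal to $1$ within distance $4\rho^{1-\eta}$ of $z$, with $|\chi'|\le C/|I|$. Then $u''=u+\chi(u'-u)$ satisfies $[u'']\le CH\le\rho^{-\eta}$. By Lemma~\ref{l:local}, $\beta_\tau(u')(z)=\beta_\tau(u'')(z)+O(\rho^\infty)$.

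Let $F$ be the function $v\mapsto A_\tau(v)(z)$ truncated at $\pm C\delta(\rho)$. By the Markov property and Corollary~\ref{c:bounds}, $\beta_\tau(\cdot)(z)=\TT_\tau F+O(\rho^\infty)$ at $u$ and at $u''$. Now \eqref{feller} gives \eqref{beta}.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

Until the last step of the proof of Theorem~\ref{t:main}, we assume that $c_n=0$, that the $h_n$ have a common period, and that $h_n\to h$ uniformly with $[h_n]_\gamma\le N$. The sets $\K_H$ are compact modulo the period. An index $n$ refers to the drift $\M(h_n)$, and $\nu_n$ is the reversible measure from (F3). Constants may now depend on the period.

\subsection{Convergence in law}

\begin{proposition}\label{p:weak}
\begin{enumerate}
\item[(i)] If $[u_0]<\infty$, then $\lim_{H\to\infty}\sup_n\P(\sup_{t\le T}[u^n_t]>H)=0$ for every $T$.
\item[(ii)] For all $t>0$ and $H$, we have $\sup_{u\in\K_H}\|A^n_t(u)-A_t^m(u)\|\to0$ as $n,m\to\infty$.
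\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $F^n_H(u)$ be the probability in (i) for the initial condition $u$. Cut $[0,T]$ into steps of length $r^2$, where $r^{-\eta}=H/2$. By stationarity, Lemma~\ref{l:gibbs}(b) and Corollary~\ref{c:bounds}(iii),
$$\epsilon_H:=\sup_n\int F_H^n\,d\nu_n\to0\qquad\text{as }H\to\infty.$$
Fix $t_*>0$ and let $B_\vartheta$ be the set in Lemma~\ref{l:gibbs}(c). Averaging \eqref{feller} over $B_\vartheta$ and using the invariance of $\nu_n$, we get
$$\TT^n_{t_*}F_H^n(u_0)\le\frac{\epsilon_H}{\inf_n\nu_n(B_\vartheta)}+C(t_*,u_0)\vartheta.$$
Let $H\to\infty$ and then $\vartheta\to0$. This controls the times $t\ge t_*$. The times $t\le t_*$ are controlled by Corollary~\ref{c:bounds}(iii), with an error probability that vanishes as $t_*\to0$.

(ii) Let $F$ be a smooth cylindrical function that is invariant under adding the period to $u$. Fix $\lambda,t_*>0$ and put $f_n=\int_0^\infty e^{-\lambda t}\TT^n_{t_*+t}F\,dt$. By (F2) and (F3), for $\phi=f_n-f_m$ and $i\in\{n,m\}$,
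\begin{equation}\label{form}
\int\Bigl(\lambda f_i\phi+\tfrac12\langle\nabla f_i,\nabla\phi\rangle-\phi\,\TT^i_{t_*}F\Bigr)d\nu_i=0.
\end{equation}
By Proposition~\ref{p:grad}, the integrands are equicontinuous on each $\K_H$ and bounded by a fixed polynomial in $[u]$. By Lemma~\ref{l:gibbs}(a,b), we may replace $\nu_i$ by $\nu$ at the cost of an error $o(1)$ as $n,m\to\infty$. Subtracting the two identities and dropping the term $\frac12\|\nabla\phi\|_2^2$ gives
$$\limsup_{n,m}\lambda\|f_n-f_m\|_{L^2(\nu)}\le2\sup_n\|\TT^n_{t_*}F-F\|_{L^2(\nu)}.$$
By Proposition~\ref{p:apriori}, the right-hand side tends to $0$ as $t_*\to0$. So the resolvents $\int_0^\infty e^{-\lambda t}\TT^n_tF\,dt$ form a Cauchy sequence in $L^2(\nu)$. They are equicontinuous on each $\K_H$ by \eqref{feller}. By Lemma~\ref{l:gibbs}(c), they converge at every $u$ with $[u]<\infty$.

The functions $t\mapsto\TT^n_tF(u)$ are locally equicontinuous on $(0,\infty)$. To see this, write $\TT^n_{t+s}=\TT^n_s\TT^n_t$ and use \eqref{feller} and Corollary~\ref{c:bounds}. By uniqueness of Laplace transforms, $\TT^n_tF(u)$ converges for every $t>0$.

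The period may be replaced by any of its multiples. Moreover, the laws of $u^n_t$ are tight in $C(\T)$, by (i) and Corollary~\ref{c:bounds}(i). Hence these laws converge. By uniform integrability, $A^n_t(u)$ converges in $C(\T)$. Finally, \eqref{feller} and uniform integrability show that the $A_t^n$ are equicontinuous on $\K_H$, so the convergence is uniform there.
\end{proof}

\subsection{Comparison over a short time}\label{s:short}

\begin{proposition}\label{p:short}
There is $\kappa_0>0$ with the following property. Let $H\ge1$ and $T\le T_0(H)$. Let $u^n,u^m$ have the same noise and the same initial condition $u_0$. Then
$$\limsup_{n,m\to\infty}\ \sup_{u_0\in\K_H}\ \sup_x\|u^n_T(x)-u_T^m(x)\|_{L_2}\le C_HT^{1+\kappa_0}.$$
\end{proposition}

\begin{proof}
Let $\tau_*=2^{-J}T\in(T^{10}/2,T^{10}]$. We consider the dyadic subintervals $Q$ of $[0,T]$ of length at least $\tau_*$. The symbol $\Delta$ denotes the difference between a quantity for $u^n$ and the same quantity for $u^m$. Terms $o(1)$ vanish as $n,m\to\infty$ with $T$ fixed, uniformly in $u_0\in\K_H$. Let $\mathsf d$ be the supremum of $\|\Delta u_t(x)\|_{L_2}$ over $x\in\T$ and over multiples $t\le T$ of $\tau_*$. It is finite. By Corollary~\ref{c:bounds}(iii), both solutions stay in $\K_{H+1}$ on $[0,T]$ outside an event of probability $O(T^\infty)$.

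\textbf{Step 1: decomposition.} For $Q=[s,s+\tau]$ put
$$t_Q=s+\tau,\qquad D_Q=D_{s,s+\tau},\qquad A_Q=\E(D_Q|\F_s)=A_\tau(u_s).$$
If $\tau=\tau_*$, put $M_Q=D_Q-A_Q$. Otherwise let $Q',Q''$ be the left and right halves of $Q$, and put
$$M_Q=P_{\tau/2}A_{Q'}+A_{Q''}-A_Q=A_{Q''}-\E(A_{Q''}|\F_s).$$
In both cases $M_Q$ is $\F_{t_Q}$-measurable and $\E(M_Q|\F_s)=0$. For a multiple $t$ of $\tau_*$, telescoping gives
\begin{equation}\label{sew}
\Delta u_t=\Delta D_t=\sum_{Q\subset[0,t]\text{ maximal}}P_{t-t_Q}\Delta A_Q+\sum_{Q\subset[0,t]}P_{t-t_Q}\Delta M_Q .
\end{equation}
The first sum contains at most one interval of each length.

Write $\Delta A_Q=(A^n_\tau(u^n_s)-A^n_\tau(u_s^m))+(A^n_\tau-A_\tau^m)(u^m_s)$. By Lemma~\ref{l:lip}, Proposition~\ref{p:weak}(ii) and Corollary~\ref{c:bounds}(ii),
\begin{equation}\label{mu}
\sup_z\|\Delta A_Q(z)\|_{L_2}\le\mu_\tau:=\tau^{\gamma/4-K\eta}\min(\mathsf d,\tau^{1/4})+O(T^\infty)+o(1).
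\end{equation}
For small $T$, the first sum in \eqref{sew} therefore has norm at most $\mathsf d/2+O(T^\infty)+o(1)$. If $\tau>\tau_*$, then $\|\Delta M_Q(z)\|_{L_2}\le\mu_{\tau/2}$. If $\tau=\tau_*$, then $\|\Delta M_Q(z)\|_{L_2}\le C\tau_*^{(1+\gamma)/4-K\eta}$.

\textbf{Step 2: decorrelation in space.} Condition on $\F_s$, on the event that both solutions are in $\K_{H+1}$ at time $s$. Apply Lemma~\ref{l:local} with $r=\sqrt\tau$, resampling the noise at distance more than $2\ell$ from $z$. It shows that $D_Q(z)$ and $D_{Q''}(z)$ are within $O(\tau^\infty)$, in $L_2$, of functions of the noise in $Q\times[z-2\ell,z+2\ell]$. This property is preserved by conditioning on the noise up to a given time, and by centring. So it holds for $\Delta M_Q(z)$, with a centred approximation. Consequently,
$$\E\,\Delta M_Q(z)\Delta M_Q(z')=O(T^\infty)\qquad\text{if }|z-z'|>4\ell.$$
Put $\mu=\sup_z\|\Delta M_Q(z)\|_{L_2}$. Since $p_\sigma\le C\sigma^{-1/2}$, we get
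$$\|P_\sigma\Delta M_Q(x)\|^2_{L_2}\le\mu^2\min(1,C\ell\sigma^{-1/2})+O(T^\infty).$$

\textbf{Step 3: summation.} The terms of the second sum in \eqref{sew} with a given length $\tau$ are orthogonal. Their $i$-th term from the right, $i\ge0$, has $t-t_Q\ge i\tau$. Let $\bar\mu$ be the bound on $\mu$ from Step 1. By Step 2, these terms have total norm at most
$$C\tau^{-\eta}(T/\tau)^{1/4}\bar\mu+O(T^\infty).$$
For $\tau=\tau_*$ this is at most $CT^{1/4}\tau_*^{\gamma/4-K\eta}\le CT^2$. For $\tau>\tau_*$ use \eqref{mu} together with
$$\tau^{(\gamma-1)/4}\min(\mathsf d,\tau^{1/4})\le\mathsf d^\gamma\qquad\text{and}\qquad\tau\ge T^{10}/2.$$
There are $O(\log(1/T))$ lengths. Altogether,
$$\mathsf d\le\mathsf d/2+T^{1/4-K\eta}\mathsf d^\gamma+C_HT^2+o(1).$$
By Young's inequality, $\mathsf d\le CT^{(1/4-K\eta)/(1-\gamma)}+C_HT^2+o(1)$. Since $\gamma>3/4$, the first exponent exceeds $1$ for small $\eta$.
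\end{proof}

\subsection{Strong convergence}

\begin{proof}[Proof of Theorem~\ref{t:main}]
\textbf{Step 1: convergence at a fixed time in the periodic case.} Fix $t>0$ and $\epsilon>0$. By Proposition~\ref{p:weak}(i), there is $H$ such that $\P(\sup_{s\le t}[u^m_s]>H)\le\epsilon$ for all $m$. Let $\Psi_{s,t}$ be the solution map of the $n$-th equation from time $s$ to time $t$. Put
$$F(v)=\int_\T\arctan v,\qquad d(v,v')=\|\arctan v-\arctan v'\|_1.$$

Fix a small $t_*\in(0,t)$. Let $v,v'\in\K_{H+1}$ and $s\le t-t_*$. Then $v\vee v'$ and $v\wedge v'$ also lie in $\K_{H+1}$. By (F1) and \eqref{feller},
\begin{equation}\label{contract}
\E\,d(\Psi_{s,t}v,\Psi_{s,t}v')\le\TT^n_{t-s}F(v\vee v')-\TT^n_{t-s}F(v\wedge v')\le C_{H,t_*}\|v-v'\|_1.
\end{equation}

Divide $[0,t-t_*]$ into $M$ steps of length $T$, with endpoints $t_j=jT$. Put $Z_j=\Psi_{t_j,t}u^m_{t_j}$, so that $Z_0=u^n_t$. Let $G_j=\{u^m_{t_j}\in\K_H\}$. Apply \eqref{contract}, conditionally on $\F_{t_{j+1}}$, to
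$$v=\Psi_{t_j,t_{j+1}}u^m_{t_j},\qquad v'=u^m_{t_{j+1}}.$$
On $G_j$, both lie in $\K_{H+1}$ except with probability $O(T^\infty)$. Proposition~\ref{p:short} bounds their expected distance. Therefore
$$\limsup_{n,m}\E\bigl[\mathbf 1_{G_j}d(Z_j,Z_{j+1})\bigr]\le C_{H,t_*}T^{1+\kappa_0}.$$
Next, $Z_M$ and $u_t^m$ start from the same state at time $t-t_*$. So $\E[\mathbf 1_{G_M}d(Z_M,u^m_t)]\le C\delta(\sqrt{t_*})$ by Corollary~\ref{c:bounds}(ii). Summing these bounds,
$$\limsup_{n,m}\E\,d(u^n_t,u_t^m)\le\pi\epsilon+C_{H,t_*}\,t\,T^{\kappa_0}+C\delta(\sqrt{t_*}).$$
Let $T\to0$, then $t_*\to0$, and then $\epsilon\to0$. The left-hand side must vanish.

\textbf{Step 2: uniform convergence.} Apply Proposition~\ref{p:apriori} on a time grid of mesh $r^2$. Together with Proposition~\ref{p:weak}(i), it gives a modulus of continuity for $u^n$ in space and time, in probability and uniformly in $n$. So the laws of $u^n$ are tight in the space of continuous functions on any bounded time interval. By Step 1, $(u^n)$ is a Cauchy sequence in probability in that space.

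\textbf{Step 3: the general case.} By Corollary~\ref{c:bounds}(i), the variables $\sup_{t\le T}\|u^n_t\|$ are tight if $c_n=0$. By Girsanov's theorem, they remain tight for uniformly bounded $c_n$. It therefore suffices to find, for each $R$, periodic functions $\hat h_n$ as in Steps 1--2 with $\M(\hat h_n)=\M(h_n)+c_n$ on $[-R,R]$. Indeed, the corresponding solutions agree until they leave $[-R,R]$.

The primitives $\mathsf c_n(z)=\int_0^zc_n$ converge locally uniformly. Choose a constant $E$ such that $E\ge4|\mathsf c_n|$ on $[-2R,2R]$ for all $n$. On this interval solve
$$(e^{2h_n}\psi_n')'=e^{2h_n}(E-4\mathsf c_n)\psi_n,\qquad\psi_n(0)=1,\quad\psi_n'(0)=0.$$
Then $\psi_n\ge1$. The integral form of this equation shows that $\psi_n$ converges in $C^1$. The function $k_n=\log\psi_n$ satisfies $k_n''+(k_n')^2+2h_n'k_n'=E-4\mathsf c_n$. Hence $\M(h_n+k_n)=\M(h_n)+c_n$. Multiply $h_n+k_n$ by a fixed cutoff that equals $1$ near $[-R,R]$ and is supported in $(-2R,2R)$, and extend periodically. This gives $\hat h_n$.

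Each $u^n$ is adapted to the filtration of $W$, and so is the limit. Two approximating sequences can be interlaced into one, so they have the same limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:besov}]
Put $h_n=\mathsf Hb_n$ and $c_n=\mathsf Lb_n$. The operator $\mathsf H$ is bounded from $\C^\beta$ to $\C^{\beta+3}$, and $\mathsf L$ is bounded from $\C^\beta$ to $L^\infty$, for every $\beta$. So Theorem~\ref{t:main} applies with any $\gamma\in(3/4,1)$ less than $\alpha+3$. It remains to note that $\M(h_n)+c_n=b_n-\frac12h_n'h_n''$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sob}]
For $\mu\ge1$ let $e_\mu(z)=e^{-2\mu z}\mathbf 1_{z\ge0}$. By Young's inequality,
$$\|\mu e_\mu*f\|_{p,\mathrm{ul}}\le C\|f\|_{p,\mathrm{ul}},\qquad\|e_\mu*f\|_{p,\mathrm{ul}}\le C\mu^{-1+1/p}\|f\|_{p/2,\mathrm{ul}}.$$
So for one large $\mu$ and all $n$, the equation
$$j_n=e_\mu*\bigl(8\mu Q_n-(j_n-4Q_n)^2\bigr)$$
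has a unique solution in a fixed ball of $\|\cdot\|_{p,\mathrm{ul}}$, by the contraction principle. The same holds with $Q$ in place of $Q_n$. Each $j_n$ is bounded and smooth. The $j_n$ are bounded in $W^{1,p/2}_{\mathrm{loc}}$, and every limit point solves the equation for $Q$. Hence they converge locally uniformly.

The function $v_n=\mu+j_n-4Q_n$ satisfies $v_n'+v_n^2=\mu^2-4Q_n'$. So $h_n(z)=\int_0^zv_n$ satisfies $\M(h_n)=Q_n''$. These functions converge locally uniformly, and $\sup_n[h_n]_{1-1/p}<\infty$. Since $1-1/p>3/4$, Theorem~\ref{t:main} applies.

By interlacing, the limit depends only on $(Q,c)$. Mollification is an allowed approximation for every decomposition $b=Q''+c$, so the limit depends only on $b$.
\end{proof}

\appendix
\section{Proofs of technical results}

\begin{lemma}\label{l:mid}
Let $(\eps,\Lambda)$ be admissible, $k\ge0$, $\eps_k=\eps2^{-k\gamma/2}$ and $R=10\sqrt{\Lambda+4k}$. Let $\sigma$ be smooth, with
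$$|\sigma^2-1|\le C\eps,\qquad|\sigma^2(z)-\sigma^2(z')|\le C\eps_k|z-z'|^\gamma.$$
Let $Z(a,a',\xi)$ be the $\Phi(\xi)$-quantile of the midpoint of the bridge of $dy=\sigma(y)\,dB$ from $a$ to $a'$ over an interval of length $2$. Put $\bar z=(a+a')/2$ and $\sigma_0=\sigma(\bar z)$. If $|a-a'|\le R$ and $|\xi|\le R$, then
$$\Bigl|Z-\bar z-\frac{\sigma_0\xi}{\sqrt2}\Bigr|+\Bigl|\partial_\xi Z-\frac{\sigma_0}{\sqrt2}\Bigr|+\Bigl|\partial_aZ-\frac12\Bigr|+\Bigl|\partial_{a'}Z-\frac12\Bigr|\le\eps\Lambda^K2^{-k/4}.$$
\end{lemma}

\begin{proof}
Let $\Gamma_t$ be the centred Gaussian density of variance $t$, and let $\lambda=1/\Lambda$. Let $q_t(a,z)$ be the transition density of $y$. We use Levi's parametrix \cite{Fr}:
$$q=q^0+\sum_{n\ge1}q^0*\mathcal E^{*n},\qquad q^0_t(a,z)=\Gamma_{\sigma^2(z)t}(a-z),\qquad\mathcal E=\tfrac12(\sigma^2(a)-\sigma^2(z))\partial_a^2q^0.$$
Since $\eps\ll\lambda$, for $t\le1$ and $i=0,1$ we have
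$$|\mathcal E_t|\le C\eps_k\Lambda^2t^{\gamma/2-1}\Gamma_{(1+\lambda)t}(a-z),\qquad|\partial_a^iq^0_t|\le C\Lambda t^{-i/2}\Gamma_{(1+\lambda)t}(a-z).$$
We sum the series using the semigroup property of $\Gamma_{(1+\lambda)t}$. We then replace $\sigma(z)$ by $\sigma_0$, which is held fixed in all differentiations. This gives
\begin{equation}\label{para}
\bigl|\partial_a^i\bigl(q_1(a,z)-\Gamma_{\sigma_0^2}(a-z)\bigr)\bigr|\le C\eps_k\Lambda^3R\,\Gamma_{1+\lambda}(a-z),\qquad i=0,1.
\end{equation}
The same holds with $a'$ in place of $a$.

The diffusion is reversible with respect to $\sigma^{-2}dz$. So the density $\pi$ of the midpoint is proportional to $q_1(a,z)q_1(a',z)\sigma^2(z)$. Its Gaussian counterpart is $\pi_0(z)=\Gamma_{\sigma_0^2/2}(z-\bar z)$, and we have
$$\Gamma_t(a-z)\Gamma_t(a'-z)=\Gamma_{2t}(a-a')\Gamma_{t/2}(z-\bar z).$$
Let $\vartheta$ denote any quantity of the form $C\eps_k(\Lambda R)^Ke^{K\lambda R^2}$. Since $\lambda R^2\le100+400k/\Lambda$ and $\gamma/2>3/8$, every such quantity is at most $\eps\Lambda^K2^{-k/4}$, with a larger $K$. In particular $R\vartheta$ is small. Multiplying the estimates \eqref{para} and normalising, we obtain
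$$|\pi-\pi_0|+|\partial_a(\pi-\pi_0)|\le\vartheta\,\Gamma_{1/2+\lambda}(z-\bar z).$$

Let $\Pi,\Pi_0$ be the corresponding distribution functions. Integrate the last bound from $-\infty$ if $z\le\bar z$, and from $+\infty$ otherwise. For $|z-\bar z|\le2R$ this gives
$$|\Pi-\Pi_0|+|\partial_a(\Pi-\Pi_0)|+|\pi-\pi_0|\le\vartheta\,\pi_0(z).$$
In this range $\pi_0$ changes by a bounded factor over distances $1/R$. So the solution of $\Pi(Z)=\Phi(\xi)$ is within $\vartheta$ of $\bar z+\sigma_0\xi/\sqrt2$. The bounds on the derivatives now follow from
$$\partial_\xi Z=\Phi'(\xi)/\pi(Z),\qquad\partial_aZ=-\partial_a\Pi(Z)/\pi(Z),\qquad\partial_a\Pi_0=-\pi_0/2,$$
and from the symmetry between $a$ and $a'$.
\end{proof}

\begin{lemma}\label{l:schauder}
Let $f$ be bounded and measurable on $[0,1]^2$. Suppose that $|\iint\psi f|\le\theta2^{-5j/4}$ for every $j\ge1$ and every test function $\psi$ of level $j$, as defined in the proof of Proposition~\ref{p:stat}. Then $\sup_{t\le1}\|\int_0^tS_{t-s}f_s\,ds\|\le C\theta$.
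\end{lemma}

\begin{proof}
Fix $(t,x)$. By a smooth partition of unity, write the Dirichlet heat kernel as $\sum_{i\ge1}k_i(s,y)$, where $t-s$ is comparable to $4^{-i}$ on the support of $k_i$. Each $k_i$ vanishes at $y=0,1$, and by the method of images
$$|k_i|+4^{-i}(|\partial_sk_i|+|\partial_y^2k_i|)\le C2^ie^{-2^i|x-y|}.$$
Let $\mathsf I_j$ denote piecewise linear interpolation in space at mesh $2^{-j}$, combined with piecewise constant interpolation in time at mesh $4^{-j}$.

The function $\mathsf I_ik_i$ is a combination of test functions of level $i$, whose coefficients have absolute sum at most $C2^i$. For $j>i$, the function $(\mathsf I_j-\mathsf I_{j-1})k_i$ is a combination of test functions of level $j$. Its coefficients have absolute sum at most $C2^i4^{i-j}8^{j-i}=C2^j$. Hence
$$\Bigl|\iint k_if\Bigr|\le C\theta\sum_{j\ge i}2^{-j/4}\le C\theta2^{-i/4},$$
and we sum over $i$.
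\end{proof}

\begin{lemma}\label{l:gibbs}
In the setting of Section~\ref{s:proofs} the following hold.
\begin{enumerate}
\item[(a)] The measures $\nu_n$ converge weakly to a probability measure $\nu$.
\item[(b)] $\sup_n\nu_n([u]>H)\le Ce^{-H^2/C}$, and the same bound holds for $\nu$.
\item[(c)] Let $[u_0]<\infty$. There is $H_0$ such that, for every $\vartheta>0$, the set $B_\vartheta=\{u\in\K_{H_0}:\|u-u_0\|\le\vartheta\}$ satisfies $\inf_n\nu_n(B_\vartheta)>0$ and $\nu(B_\vartheta)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on $\nu_n$ in (b) follows from \eqref{tail} with $R=0$ and chaining. It implies tightness. The finite-dimensional densities of $\nu_n$ are normalised products of transition densities, and these converge by (F4). This proves (a), and (b) passes to the limit.

For (c), put $H=[u_0]+2$ and take a grid of mesh $l$. By the Gaussian lower bound, with probability bounded below uniformly in $n$, all grid values of $u$ are within $l$ of those of $u_0$. Given these values, the pieces between grid points are independent bridges, to which \eqref{tail} applies with $R=Hl^{-\eta}$. By chaining, each piece has H\"older seminorm of order $\frac12-\eta$ at most $C(1+R)l^\eta\le CH$, with probability at least $1/2$. When this holds for all pieces, $[u]\le CH=:H_0$ and $\|u-u_0\|\le CHl^{1/2-\eta}$. Choose $l$ small. The bound for $\nu$ follows because $B_\vartheta$ is closed.
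\end{proof}

\end{document}
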